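\documentclass[12pt,centertags,oneside]{amsart}
\usepackage[textwidth=15cm,textheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\e}{\epsilon}
\newcommand{\Trs}{\operatorname{Tr_s}}
\DeclareMathOperator{\Tr}{Tr}
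\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}

\title{Anosov flow, analytic torsion form, and dynamical zeta form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a smooth family of Anosov flows we attach zeta forms on the parameter space. They extend the logarithm of the Ruelle zeta function to higher degree: a closed orbit is weighted by a power of the Euler class of the circle bundle it sweeps out. We prove that their values at zero compute the Bismut-Lott torsion classes of a difference of two unitarily flat bundles of the same rank, provided zero is not a resonance. This is a Fried formula for families, valid in every dimension and every positive degree. In particular, the Miller-Morita-Mumford numbers of a surface bundle are regularised sums over closed geodesics.
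\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fried \cite{F87} asked when the analytic torsion of a manifold can be read from the closed orbits of a flow. We answer the corresponding question for families of Anosov flows, by comparing
\begin{itemize}
\item on the spectral side, the higher analytic torsion classes of Bismut and Lott;
\item on the dynamical side, a polylogarithmic series over the closed orbits, regularised by analytic continuation.
\end{itemize}

\subsection{Background}
Consider an acyclic unitarily flat vector bundle on a closed manifold. Fried's conjecture predicts that, for suitable flows, its Ray-Singer torsion is the absolute value at zero of the twisted Ruelle zeta function. Fried proved it for geodesic flows of hyperbolic manifolds \cite{F86} and for Morse-Smale flows without fixed points \cite{F87}. Shen \cite{S18} treated locally symmetric spaces. Shen and Yu \cite{SY} obtained a formula for all Morse-Smale flows from the Bismut-Zhang theorem \cite{BZ}.

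For an Anosov flow the zeta function is meromorphic \cite{GLP,DZ16}. The conjecture was established for classes of three-dimensional flows by S\'anchez-Morgado \cite{SM} and by Dang, Guillarmou, Rivi\`ere and Shen \cite{DGRS}. The latter also showed that the value at zero is locally constant in the flow as long as zero is not a resonance. Chaubet-Dang \cite{CD} and Bismut-Shen \cite{BS} corrected this value by the resonant states at zero. The uncorrected formula can fail \cite{BeL}.

The Ray-Singer torsion is the degree zero part of an even form $\cT$, defined by Bismut and Lott \cite{BL} on the base of a fibre bundle. The components of positive degree detect exotic smooth structures and tautological classes, see \cite{Go}. They have been compared with Morse-theoretic invariants in \cite{BG,Go,PZZ,PY}, where the underlying flows are gradients and have no closed orbits. Families of Anosov flows are studied in \cite{BS}, at the level of the determinant line. Closed orbits have entered the higher classes through circle actions. The model is a circle bundle with Euler class $e$ and holonomy $z\neq1$, whose torsion in degree $2k$ is a multiple of the real or imaginary part of $\Li_{k+1}(z)e^k$ \cite[Corollary 4.14]{BL}. We know of no earlier formula for these classes in terms of a chaotic flow.

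\subsection{A dynamical zeta form}
Let $\pi:M\to S$ be a smooth bundle over a compact manifold, with closed fibre $X$. Let $Z$ be a vertical vector field which is Anosov on each fibre. Let $F_0,F_1$ be unitarily flat bundles on $M$ of the same rank. Fix a real $1$-form $\alpha$ on $M$ with $\alpha(Z)=1$, and an integer $k\geq1$.

Let $\gamma$ be a closed orbit, possibly iterated. Write $\ell_\gamma$ for its period, $m_\gamma$ for its multiplicity, $P_\gamma$ for its linearised Poincar\'e map in backward time, and $\rho_i(\gamma)$ for the parallel transport of $F_i$ along it. Set
\begin{equation}
c_\gamma=\sgn\det(1-P_\gamma)\,\big(\Tr\rho_1(\gamma)-\Tr\rho_0(\gamma)\big).
\end{equation}
The continuations of $\gamma$ to other fibres form a manifold $S_\gamma$, locally diffeomorphic to $S$. The underlying primitive orbits form an oriented circle bundle $\Gamma_\gamma\to S_\gamma$. Let $e_\gamma$ be its Euler class. We want to give a value to the divergent series
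\begin{equation}\label{formal}
\sum_\gamma \frac{c_\gamma}{m_\gamma^{k+1}}\,e_\gamma^k .
\end{equation}
For $k=0$ it would be the logarithm at zero of a quotient of two Ruelle zeta functions.

Let $\bd$ be the de Rham operator of $M$ with coefficients in $F_i$, and let $L=[\bd,i_Z]$. The resonances of a fibre are the poles of the meromorphic continuation of $(L+s)^{-1}$ on that fibre. Put
\begin{equation}\label{theta0}
\theta=s\alpha-i_Z(L+s)^{-1}d(s\alpha),\qquad d(s\alpha)=ds\wedge\alpha+s\,d\alpha .
\end{equation}
Let $\Str$ be the fibrewise supertrace for $F_1$ minus the one for $F_0$, defined in Section \ref{sStr}. The \emph{zeta form} $\Xi_k(s)$ is the $2k$-form on $S$ which is the coefficient of $ds$ in
\begin{equation}\label{eta}
\frac{k!}{(2k+1)!}\Str\big[\theta^{2k+1}\big].
\end{equation}

\begin{prop}\label{prop0}
At each point of $S$, $\Xi_k(s)$ is meromorphic on $\bC$, with poles only at resonances. For $\Re s\gg1$,
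\begin{equation}\label{series}
\Xi_k(s)=\sum_\gamma c_\gamma\,\Xi_{k,\gamma}(s).
\end{equation}
Here $e^{s\ell_\gamma}\Xi_{k,\gamma}(s)$ is a polynomial in $s$ depending only on the restrictions of $Z$ and $\alpha$ to $\Gamma_\gamma$. The form $\int_0^\infty\Xi_{k,\gamma}(s)ds$ on $S_\gamma$ is closed and represents $m_\gamma^{-k-1}e_\gamma^k$.
\end{prop}

Suppose now that $S$ is closed, oriented and of dimension $2k$, and that $0$ is not a resonance on any fibre. If a path $\sigma$ from $0$ to $+\infty$ avoids all resonances, the natural value of \eqref{formal} is
\begin{equation}\label{zetapath}
\zeta_k(F_1,F_0)=\int_S\int_\sigma\Xi_k(s)\,ds .
\end{equation}
Such a path need not exist, because the resonances move with the fibre. In Section \ref{sValue} we define $\zeta_k$ in general, by a finite rank modification on a compact part of the path.

\subsection{The main result of the paper}
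Let $\cT(F_i)$ be the Bismut-Lott torsion form, with the normalisation of \cite{BL}. When $0$ is not a resonance, $F_i$ is fibrewise acyclic. Then $\cT(F_i)$ is closed and its class depends only on $M\to S$ and $F_i$.

\begin{thm}\label{main}
Let $S$ be closed, oriented and of dimension $2k>0$. Assume that $0$ is not a resonance for $F_0$ or $F_1$ on any fibre. Then
\begin{equation}\label{eqmain}
\frac{4^k(k!)^2}{(2k+1)!}\int_S\big(\cT(F_1)-\cT(F_0)\big)=\Re\big[(2\pi i)^{-k}\zeta_k(F_1,F_0)\big].
\end{equation}
\end{thm}

The factor on the left is the Chern normalisation of \cite{BG}. Over an arbitrary base, \eqref{eqmain} determines the class of $\cT(F_1)-\cT(F_0)$ in positive degree, since a real cohomology class is determined by its integrals over closed oriented manifolds. The theorem also shows that the right side does not depend on $\alpha$, on the path, on the finite rank modification, or on the flow. We make no assumption on the dimension, on transitivity, or on an invariant volume or contact form.

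Complex conjugation of $F$ multiplies the degree $2k$ part of $\cT(F)$ by $(-1)^k$. Taking $F_1=F$ and $F_0=\overline F$ gives an absolute formula.

\begin{cor}
Let $k$ be odd and let $0$ not be a resonance for $F$ on any fibre. Then
\[
\frac{4^k(k!)^2}{(2k+1)!}\int_S\cT(F)=\frac12\Re\big[(2\pi i)^{-k}\zeta_k(F,\overline F)\big].
\]
\end{cor}

Here is a case in which the hypothesis on resonances holds automatically. Let $Y\to S$ be a bundle of closed oriented surfaces with fibrewise metrics of negative curvature. Let $e\in H^2(Y)$ be the Euler class of its vertical tangent bundle. Let $M\to Y$ be the unit circle bundle and $Z$ the geodesic vector field.

\begin{cor}\label{corMMM}
Assume that the holonomy of $F_i$ around the circles of $M\to Y$ is a scalar $z_i\neq1$. Then
\[
\Re\big[(2\pi i)^{-k}\zeta_k(F_1,F_0)\big]
=\rk F_0\cdot\Re\big[(2\pi i)^{-k}\big(\Li_{k+1}(z_1)-\Li_{k+1}(z_0)\big)\big]\int_Ye^{k+1}.
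\]
\end{cor}

If $e$ is divisible by an integer $q\geq3$, there are line bundles with $z_1=\overline z_0=e^{2\pi i/q}$. For $k=1$ the corollary then expresses the signature $\frac13\int_Ye^2$ of $Y$ through the closed geodesics of its fibres.

Three things are not proved here. For even $k$ we obtain only differences of torsion classes. We exclude a resonance at zero. Unlike \cite{SY}, we allow neither fixed points nor non-unitary bundles.

The proof rests on the fact that $\bd+\theta$ is a flat acyclic superconnection, which joins $\bd$ at $s=0$ to an almost local one at $s=+\infty$. We deform $i_Z$ to a nearby differential for which $L$ becomes elliptic. For the deformed family, \eqref{eqmain} follows from a transgression formula. We then remove the deformation, using weights adapted to each frequency scale to control the supertraces.

Several ingredients come from earlier work. The anisotropic spaces are those of Faure-Roy-Sj\"ostrand and Faure-Sj\"ostrand \cite{FRS,FS}. The approximation by elliptic operators is inspired by the stochastic stability theorem of Dyatlov-Zworski \cite{DZ15}. Comparing two flat bundles to cancel local terms is a classical device, used for torsion forms in \cite{PY}. Forms like \eqref{eta} underlie Karoubi's relative Chern character \cite{K}. Our finite rank modification is a Grushin problem, and plays the role of the spectral sections of Melrose-Piazza \cite{MP}.

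\subsection{Organisation of the paper}
Section \ref{S1} contains the algebra of relative supertraces and torsion forms. Section \ref{S2} introduces the elliptic deformation and proves estimates which are uniform in it. In Section \ref{S3} we prove Proposition \ref{prop0} and define $\zeta_k$. Theorem \ref{main} and Corollary \ref{corMMM} are proved in Section \ref{S4}.

\section{Preliminary}\label{S1}

In Section \ref{sStr} we define the relative supertrace. In Section \ref{sT} we extend the torsion form to pseudodifferential superconnections. In Section \ref{sFlat} we construct the flat superconnections that we shall use.

\subsection{The relative supertrace}\label{sStr}
Choose a horizontal distribution contained in $\ker\alpha$, and a fibre metric for which $Z$ is a unit vector dual to $\alpha$. Then $\Omega(M,F_i)=\Omega(S,\cE_i)$ with $\cE_i=\Omega(X,F_i)$, and $\bd$ is a flat superconnection of total degree $1$. We keep the notation $\bd$ when parameters are added to $S$. An \emph{operator} is a family of fibrewise operators with coefficients in forms on the base, and $T^{[j]}$ is its component of form degree $j$. Brackets are supercommutators, and $\sN$ is the number operator of the fibre.

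Operators always come in pairs $T=(T_0,T_1)$, acting on $\cE_0$ and $\cE_1$. Let $\tau_i$ be the parallel transport of $F_i$ between nearby points of a fibre. A pair of pseudodifferential operators is \emph{matched} if there is an untwisted kernel $\mathsf K$, supported close to the diagonal, such that both $T_i-\mathsf K\otimes\tau_i$ are smoothing. We then put
\begin{equation}
\Str[T]=\Trs[T_1-\mathsf K\otimes\tau_1]-\Trs[T_0-\mathsf K\otimes\tau_0].
\end{equation}
This does not depend on $\mathsf K$, since the ranks are equal. We also allow $\cE_i$ to be enlarged by a finite dimensional graded Hermitian space $V_i$, with the trivial connection. Operators with smooth kernels to or from $V_i$ count as smoothing.

On kernels with small support, $\mathsf K\mapsto\mathsf K\otimes\tau_i$ respects products, adjoints and brackets with $\bd$. Hence matched pairs form an algebra, which contains the inverses of its invertible elliptic elements, and
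\begin{equation}\label{trace}
\Str\big[[T,T']\big]=0,\qquad d\Str[T]=\Str\big[[\bd,T]\big].
\end{equation}
Moreover $\Str$ vanishes on matched differential operators on $\cE_i$. The same definitions apply in the calculus with a parameter $t\geq0$ \cite[\S9]{Shu}, in which smoothing operators are $O(t^{-\infty})$. In that calculus,
\begin{equation}\label{decay}
\Str[T]=O(t^{-\infty}).
\end{equation}

Cover a fibre by finitely many small charts, with flat unitary frames of the $F_i$. Take a partition of unity $\chi_\nu$, functions $\tilde\chi_\nu$ equal to $1$ near its supports, and a compactly supported $\psi_0$ equal to $1$ near $0$. Put $E_h=\sum_\nu\chi_\nu\psi_0(hD_x)\tilde\chi_\nu$ on $\cE_i$, and $E_h=1$ on $V_i$. For a matched pair,
\begin{equation}\label{moll}
\Str[T]=\lim_{h\to0}\Str[TE_h],\qquad \Str[TE_h]=\Trs[T_1E_h]-\Trs[T_0E_h].
\end{equation}
For other pairs, \eqref{moll} is the definition of $\Str[T]$ whenever the limit exists. We shall use \eqref{trace} only for matched pairs.

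\subsection{Torsion forms}\label{sT}
Let $A=\bd+\theta$ be a flat, fibrewise acyclic superconnection of total degree $1$, where $\theta$ is a matched pair of order $0$. Let $A^*$ be its adjoint in the sense of \cite[Section I]{BL}, and set $D=\frac12(A^*-A)$. The operator $-D^2$ is elliptic, and its component of degree $0$ is positive and invertible. Define
\begin{equation}\label{log}
\log(-D^2)=\int_0^\infty\Big(\frac1{1+\mu}-(\mu-D^2)^{-1}\Big)d\mu .
\end{equation}
By the parametrix construction, $(1+\mu)(\mu-D^2)^{-1}$ is a bounded family of matched pairs of order $0$. So the integrand is $O(\mu^{-2})$ among matched pairs of order $2$, and \eqref{log} is matched. This remains true in the calculus with parameter if $D$ is elliptic with parameter. Put
\begin{equation}
f_k(x)=x^{2k+1}\log(-x^2),\qquad \sT(A)=\tfrac12\Str\big[\sN f_k'(D)\big]^{[2k]}.
\end{equation}

\begin{prop}\label{propT}
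We have $d\,\sT(A)=\Str[D^{2k+1}]^{[2k+1]}$. If $A=\bd$ and $V_i=0$, then
\begin{equation}\label{TBL}
\big(\cT(F_1)-\cT(F_0)\big)^{[2k]}=\frac{(2\pi i)^{-k}}{k!}\,\sT(\bd).
\end{equation}
\end{prop}

\begin{proof}
Let $D_u=\sum_ju^{(1-j)/2}D^{[j]}$. For an odd function $f$, the transgression formula of \cite[Section II]{BL} reads
\[
2u\,\partial_u\Str[f(D_u)]=d\Str[\sN f'(D_u)].
\]
Its proof uses only \eqref{trace}. It therefore applies to rational $f$ with real nonzero poles, and by \eqref{log} to $f_k$. In degree $2k+1$ we have $\Str[f(D_u)]=u^{-k-1/2}\Str[f(\sqrt uD)]$. So at $u=1$ the left side is the supertrace of $xf'-(2k+1)f$ evaluated at $D$. For $f=f_k$ this function is $2x^{2k+1}$, which gives the first assertion.

Now take $f(x)=xe^{x^2}$. By definition \cite[Definition 3.22]{BL}, the left side of \eqref{TBL} is $-\frac12(2\pi i)^{-k}I(0)$, where
\[
I(z)=\int_0^\infty u^{z-k}\Str\big[\sN f'(\sqrt uD)\big]^{[2k]}\frac{du}u .
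\]
The supertrace is $O(u^\infty)$ as $u\to0$, by locality of the heat kernel, and it decays exponentially at infinity. So $I$ is entire. For $\Re z\gg1$,
\[
I(z)=\Gamma(z-k)(2k+1-2z)\Str\big[\sN(-D^2)^{k-z}\big]^{[2k]}.
\]
The complex powers form a holomorphic family of matched pairs \cite{Shu}, so this identity extends to all $z$. At $z=0$ the power is a differential operator and its supertrace vanishes. Hence
\[
I(0)=-\frac{2k+1}{k!}\Str\big[\sN D^{2k}\log(-D^2)\big]^{[2k]}=-\frac2{k!}\sT(\bd).\qedhere
\]
\end{proof}

The next lemma does not require acyclicity. In it, $\bd$ may include a constant differential on $V_i$.

\begin{lem}\label{lemCS}
Let $\eta=\Str[\theta^{2k+1}]$. In degree $2k+1$,
\begin{equation}\label{CS}
\Str\big[(2D)^{2k+1}\big]=-\big(\eta+(-1)^k\overline\eta\big)+d\beta .
\end{equation}
Here $\beta$ is a universal multiple of $\int_{[0,1]^2}\Str[\mathbb A^{2k+2}]$, and $\mathbb A$ is the superconnection, over the product of the base with $[0,1]^2$, given by
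\[
\mathbb A=(1-r_2)(\bd+r_1\theta)+r_2(\bd^*+r_1\theta^*).
\]
\end{lem}

\begin{proof}
The form $\Str[\mathbb A^{2k+2}]$ is closed by \eqref{trace}. The four vertices of the square are flat superconnections. On an edge from $A_0$ to $A_1$ the curvature is $dr\,(A_1-A_0)-r(1-r)(A_1-A_0)^2$. So the integral over this edge is a fixed nonzero multiple of $\Str[(A_1-A_0)^{2k+1}]$. The edge from $\bd$ to $\bd^*$ contributes nothing in degree $2k+1$. The involution $*$ acts on $j$-forms as $(-1)^{j(j+1)/2}$ times conjugation, so $\Str[(\theta^*)^{2k+1}]=(-1)^{k+1}\overline\eta$. Stokes' formula gives \eqref{CS}.
\end{proof}

\subsection{A family of flat superconnections}\label{sFlat}
Let $\delta$ be an operator of total degree $-1$ with
\begin{equation}\label{delta}
\delta^2=0,\qquad[\delta,\alpha]=1.
\end{equation}
The basic example is $\delta=i_Z$. Let $s$ be a complex function on the base. Put
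\begin{equation}\label{LG}
\cL=[\bd,\delta],\qquad G=\cL+s\delta\alpha .
\end{equation}

\begin{lem}\label{lemflat}
Assume that $\cL+s$ is invertible, and set
\begin{equation}\label{theta}
\theta=s\alpha-\delta(\cL+s)^{-1}d(s\alpha).
\end{equation}
Then $\bd+\theta$ is flat and fibrewise acyclic, and $[\bd,G]=G\theta$. If $\cL$ is also invertible, so is $G$.
\end{lem}

\begin{proof}
Write $a=s\alpha$, $\omega=d(s\alpha)$, $R=(\cL+s)^{-1}$ and $K=\delta R$. Then $\delta$ commutes with $R$, so $K^2=0$. We have $(\bd+a)^2=\omega$ and $[\bd+a,\delta]=\cL+s$. Therefore $[\bd+a,\cL+s]=[\omega,\delta]$, and
\[
[\bd+a,K]=1+K\omega K .
\]
It follows that $(\bd+a-K\omega)^2=0$ and $[\bd+a-K\omega,K]=1$.

Next, $Ga=\cL a$ and $G\delta=(\cL+s)\delta$. Hence $G\theta=\cL a-\delta\omega=[\bd,G]$. Finally, if $\cL$ is invertible, then $(1-R\delta a)\cL^{-1}$ is the inverse of $G$.
\end{proof}

\section{Uniform estimates}\label{S2}

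Section \ref{sDef} introduces the deformation of $i_Z$, and Section \ref{sW} a family of weights. In Sections \ref{sRes} and \ref{sTr} we estimate inverses and supertraces, uniformly in the deformation.

\subsection{An elliptic deformation}\label{sDef}
For $\xi\in T^*X$, put $p(\xi)=\xi(Z)$, and let $\xi'$ be the orthogonal projection of $\xi$ on $Z^\perp=\{p=0\}$. We have $\Lambda T^*X=\Lambda(\alpha)\,\widehat\otimes\,\Lambda Z^\perp$. Choose a matched pair $Q$ of order $0$, in the calculus with parameter $t\geq0$, which acts on $\Lambda Z^\perp\otimes F_i$, lowers the degree by one, and has principal symbol
\[
-\sqrt{-1}\,(1+|\xi|^2+t^2)^{-1/2}\,i_{\xi'} .
\]
Extend $Q$ so that it anticommutes with $\alpha$ and $i_Z$. For $0\leq\e\leq1$, set
\begin{equation}
\delta_\e=i_Z+\e Q-\e^2\alpha Q^2 .
\end{equation}
Then $\delta_\e$ satisfies \eqref{delta}.

Fix a smooth path $\sigma:[0,\infty)\to\bC$ with $\sigma(0)=0$ and $\sigma(t)=t$ for large $t$. We work over the base $S\times[0,\infty)$, with $s=\sigma(t)$, and define $\cL_\e,G_\e$ by \eqref{LG}. Since $Q^2$ has order $-1$,
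\begin{equation}\label{symbol}
\cL_\e^{[0]}=L^{[0]}+\e\Op\Big(\frac{|\xi'|^2}{(1+|\xi|^2+t^2)^{1/2}}\Big)+\e\cdot(\text{order }0).
\end{equation}
The components of $\cL_\e$ of positive form degree have order $0$. The principal symbol of $L^{[0]}$ is $ip$. So for $\e>0$ the operator $\cL_\e+s$ is elliptic with parameter.

\subsection{Weights}\label{sW}
Let $H$ be the Hamiltonian vector field of $p$ on the fibrewise cotangent bundle. It is tangent to $Z^\perp$. The following is a form of the escape function of \cite{FS}.

\begin{lem}\label{lemesc}
There are smooth functions $\sm$ and $\varrho>0$ on $T^*X\setminus0$, homogeneous of degrees $0$ and $1$, and constants $\kappa,c>0$, such that on $Z^\perp\setminus0$,
\[
H\sm\leq0,\qquad H\sm+\kappa\,\sm H\log\varrho\leq-c .
\]
\end{lem}

\begin{proof}
The bundle $Z^\perp$ splits continuously into an expanded and a contracted part. Averaging along the flow gives norms with $H|\xi_+|^2\geq c|\xi_+|^2$ and $H|\xi_-|^2\leq-c|\xi_-|^2$. Put $\varrho^2=|\xi_+|^2+|\xi_-|^2$ and $y=(|\xi_-|^2-|\xi_+|^2)/\varrho^2$. For small $a>0$ we have $Hy<0$ on $\{|y|\leq1-a\}$, and $yH\varrho<0$ on $\{|y|\geq1-2a\}$. These strict inequalities persist if the quadratic forms are replaced, before averaging, by smooth approximations.

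Take for $\sm$ an odd nondecreasing function of $y$, locally constant for $|y|\geq1-a$, with positive derivative for $|y|\leq1-2a$. Take $\kappa$ small, and extend $\sm,\varrho$ off $Z^\perp$.
\end{proof}

By convexity, if $\psi$ is a function with $0\leq\psi'\leq\kappa\psi$, then
\begin{equation}\label{mono}
H\big(\sm\,\psi(\log\varrho)\big)\leq-(c/\kappa)\,\psi'(\log\varrho)\quad\text{on }Z^\perp\setminus0 .
\end{equation}
From now on $\psi(y)=e^{\kappa y}/(1+e^{\kappa y})$. For each chart in the definition of $E_h$, choose
\[
w=\chi'_\nu(x)\,\psi_1(h\varrho),\qquad\psi_1\in C_c^\infty(0,\infty),
\]
equal to $1$ near the microsupport of the $\nu$-th term of $E_h-E_{2h}$, with $\chi'_\nu$ supported in the chart. Fix an integer $j_0$. For $0<h\leq1$ and $|j|\leq j_0$, consider the \emph{weights}
\begin{equation}\label{weights}
g=N\sm\big(\log\varrho+|\log h|\,\psi(\log h\varrho)\big)\pm c_0N|\log h|\,w+j\log\varrho,
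\end{equation}
cut off near the zero section. Choose $c_0>0$ small, independently of $N$, and then $N$ large. The following properties hold uniformly in $h,j,\nu$, the sign, and the point of $S$.
\begin{enumerate}
\item[(W1)] $|\partial_x^a\partial_\xi^{a'}g|\leq C_{N,a,a'}\jap\xi^{-|a'|}\log(2+|\xi|)$.
\item[(W2)] On $Z^\perp$, for $|\xi|$ large, $Hg\leq-c_1N$, where $c_1>0$ does not depend on $N$.
\item[(W3)] The difference $g-g|_{h=1}$ is bounded for fixed $h$, and tends to $0$ locally in $C^\infty$ as $h\to0$.
\end{enumerate}
For (W1) and (W3), note that $|\log h|\leq2\log\varrho$ if $\varrho\geq h^{-1/2}$, and that $\psi(\log h\varrho)\leq h^{\kappa/2}$ otherwise. For (W2), apply \eqref{mono} to both summands of the first term. On the support of $w$, the second summand contributes at most $-c'N|\log h|$, which absorbs the term containing $w$.

Choose $N'$ with $|g|\leq(N'-1)\log(2+|\xi|)$. Let $\cH_g$ be the space of currents on a fibre with finite norm
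\[
\|u\|_g=\|\Op(e^g)u\|_{L^2}+\|u\|_{H^{-N'}} .
\]
By (W1), the calculus of variable order \cite[Appendix]{FRS} applies to $\Op(e^g)$ with uniform bounds. We write $\cH$ for the space with $h=1$ and $j=0$.

\subsection{Estimates for inverses}\label{sRes}
Consider fibrewise operators
\begin{equation}\label{P}
\cP=L^{[0]}+\Op(q)+\cW+t\Pi .
\end{equation}
Here $q\geq0$ is a scalar symbol in a fixed bounded subset of $S^1$, and $\cW$ lies in a fixed bounded set of operators of order $0$. Either $\Pi=1$ and $t\geq0$, or $\Pi$ is the orthogonal projection $i_Z\alpha$ and $t$ lies in a bounded interval of $[0,\infty)$.

By \eqref{symbol}, $\cL_\e^{[0]}+s$ has this form. So does $G_\e^{[0]}$, for bounded $t$ and $\e t\leq1$. We give $\cP$ its maximal domain in $\cH_g$. A \emph{bordered} operator is
\[
\bP=\begin{pmatrix}\cP&C\\C'&U\end{pmatrix}\quad\text{on }\cH_g\oplus V,
\]
where $V$ is finite dimensional, possibly zero, and $C,C'$ have smooth kernels.

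\begin{prop}\label{propres}
Let $N$ be large enough, depending on $j_0$ and the two bounded sets, but not on the interval for $t$.
\begin{enumerate}
\item[(a)] Every $\bP$ is Fredholm of index $0$ on every $\cH_g\oplus V$.
\item[(b)] There is $t_0$ such that, for $\Pi=1$ and $t\geq t_0$, $\cP$ is invertible on all $\cH_g$ with uniformly bounded inverse. Moreover $\|\cP^{-1}\|\leq2/t$ on $H^j$ for $|j|\leq N'+j_0$.
\item[(c)] Let $\bP$ depend continuously on a parameter, which may include the point of $S$. If $\bP$ is invertible on $\cH\oplus V$ at one value, then at nearby values it is invertible on all $\cH_g\oplus V$, with uniformly bounded inverse. The inverse, applied to smooth data, depends continuously on the parameter as a current.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that, uniformly,
\begin{equation}\label{apriori}
\|u\|_g\leq C\big(\|\cP u\|_g+\|u\|_{H^{-N'}}\big).
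\end{equation}
By Friedrichs' lemma we may take $u$ smooth. Modulo smoothing operators, $\Op(e^g)\cP=\cP_g\Op(e^g)$, where
\[
\cP_g=\cP-\Op(Hg)-i\Op(\{g,q\})+(\text{order }-1/2).
\]
Put $\nu=p/\jap\xi$, with a self-adjoint quantisation. The self-adjoint part of $(1-i\Op\nu)\cP_g$ is
\[
\Op\big(\nu^2\jap\xi+q-Hg-\nu\{g,q\}\big)+t\Pi+\cW'+(\text{order }-1/2),
\]
where $\cW'$ has order $0$ and does not depend on $g$ or $t$. By (W1) and (W2),
\[
-Hg-\nu\{g,q\}\geq c_1N-C_N|\nu|\log(2+|\xi|)-C_N\jap\xi^{-1}.
\]
The term $\nu^2\jap\xi$ absorbs the middle term. So the symbol above is at least $c_1N-C_N\jap\xi^{-1/2}$.

We apply the sharp G\aa rding inequality through Friedrichs' symmetrisation, which is linear in the symbol. Its error of order $0$ comes only from $\nu^2\jap\xi+q$, and so does not depend on $N$. We get
\[
\Re\big\langle(1-i\Op\nu)\cP_gv,v\big\rangle\geq(c_1N-C)\|v\|^2-C_N\|v\|^2_{H^{-1/4}} .
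\]
For large $N$, this and interpolation give \eqref{apriori}. The adjoint satisfies the same estimate, with $Z,g$ replaced by $-Z,-g$. Hence $\cP$ is Fredholm.

For $\Pi=1$, the sharp G\aa rding inequality also gives $\Re\langle\cP u,u\rangle_{H^j}\geq(t-C_j)\|u\|_{H^j}^2$, and similarly for the adjoint. Together with \eqref{apriori} this proves (b). Assertion (a) follows by deforming $\Pi$ linearly to $1$ and increasing $t$. This changes $\cP$ by bounded operators and preserves \eqref{apriori}.

For (c), observe that the spaces with $h=1$ are nested and contain the smooth forms densely. By (a), invertibility on one of them implies invertibility on all of them. Suppose the uniform bound fails. Then there are parameters converging to the given one, weights $g_n$ with the same $j$, and vectors $u_n$, such that $\|u_n\|_{g_n}=1$ and $\|\bP_nu_n\|_{g_n}\to0$. By compactness and \eqref{apriori}, a subsequence converges in $H^{-N'}\oplus V$ to some $u\neq0$ with $\bP u=0$. By (W3), $u$ lies in the space with $h=1$. This is a contradiction. The same compactness argument, with the uniqueness of solutions, gives continuity.
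\end{proof}

In particular, by analytic Fredholm theory, $(L^{[0]}+s)^{-1}$ is meromorphic on $\cH$ in the region allowed by $N$. Its poles are the resonances, as in \cite{FS,DZ16}.

\subsection{Estimates for supertraces}\label{sTr}
A \emph{word} is a product of at most $j_0-2$ factors of the following two kinds:
\begin{itemize}
\item matched pairs of order at most $1$, with seminorms $O(1+t)$;
\item inverses of matched pairs $\bP$, with uniform bounds as in Proposition \ref{propres}(b) or (c).
\end{itemize}
For $t\geq t_0$ we require $V_i=0$. We also require that the factors of the first kind and the operators $\cP$ are bounded, and matched, in the calculus with parameter $t$.

\begin{prop}\label{proptr}
If $N$ is large enough, there are $C,l$ such that every word $T$ satisfies
\begin{equation}\label{high}
\big|\Str[T(E_h-E_{2h})]\big|\leq C(1+t)^lh .
\end{equation}
So $\Str[T]$ exists, as a limit along $h=2^{-n}$. Moreover $|\Str[T]|\leq C(1+t)^{-2}$.
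\end{prop}

\begin{proof}
Fix a chart. Let $\chi$ be supported in it and equal to $1$ near the supports of $\tilde\chi_\nu$ and $\chi'_\nu$. Using the two flat frames, regard $\chi$ as a map $\cE_0\oplus V_0\to\cE_1\oplus V_1$ which vanishes on $V_0$.

For a matched pair $B$, the operator $B_1\chi-\chi B_0$ is microsupported over the support of $d\chi$. We also have
\[
\bP_1^{-1}\chi-\chi\bP_0^{-1}=-\bP_1^{-1}(\bP_1\chi-\chi\bP_0)\bP_0^{-1}.
\]
Hence $T_1\chi-\chi T_0$ is a finite sum of terms $T_1'\,\mathcal C\,T_0''$, where $T',T''$ are words and $\mathcal C$ is microsupported over the support of $d\chi$. Let $B_h$ be the $\nu$-th term of $E_h-E_{2h}$. Its contribution to the left side of \eqref{high} is a sum of terms
\begin{equation}\label{term}
\Trs\big[\chi^*\,T_1'\,\mathcal C\,T_0''\,B_h\big].
\end{equation}

Let $g_\pm$ be the weights \eqref{weights} with the two signs. Below, we shift $j$ at each factor according to its order. The word $T''_0$ is bounded on $\cH_{g_-}$. The operator $\mathcal C$ is bounded from $\cH_{g_-}$ to $\cH_{g_+}$, because $w=0$ near its microsupport. The operator $\chi^*T'_1$ is bounded on $\cH_{g_+}$. These bounds are uniform in $h$ and polynomial in $t$.

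Finally, $w=1$ near the microsupport of $B_h$. So the trace norm of $B_h:\cH_{g_+}\to\cH_{g_-}$ is $O(h^{2c_0N-l'})$, where $l'$ depends only on $j_0$ and $\dim X$. Taking $2c_0N\geq l'+1$ proves \eqref{high}.

It remains to treat large $t$. If $\chi_1,\chi_2$ have disjoint supports, then
\[
\chi_1\cP^{-1}\chi_2=\cP^{-1}[\cP,\chi_1]\cP^{-1}\chi_2 .
\]
The commutator is uniformly bounded on $H^j$. It is localised near the support of $\chi_1$, modulo $O(t^{-\infty})$. Iterating and using Proposition \ref{propres}(b), we get $\chi_1\cP^{-1}\chi_2=O(t^{-\infty})$ on $H^j$ for $|j|\leq j_0$. The other factors of a word have the same property.

Apply this to \eqref{term}, with $B_h$ replaced by the $\nu$-th term of $E_h$. We find $|\Str[TE_h]|\leq C_at^{-a}h^{-l'}$ for every $a$. Choose $h$ of size $t^{-l-2}$, and use \eqref{high} for the smaller dyadic scales.
\end{proof}

Expanding inverses in the form degree, we see that each supertrace of a $(2k+1)$-th power used below is a finite sum of supertraces of words. Their length is bounded in terms of $k$. We fix $j_0$ accordingly, then $N$, and then $t_0$.

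\section{The dynamical zeta form}\label{S3}

In Section \ref{sOrb} we prove Proposition \ref{prop0}. In Section \ref{sValue} we define the value at zero.

\subsection{Closed orbits}\label{sOrb}
\begin{proof}[Proof of Proposition \ref{prop0}]
Let $s=s'+t$, with $s'$ in a fixed disc and $t\geq0$. Apply Section \ref{S2} to $L^{[0]}+s$. Each $\Str[\theta^{2k+1}E_h]$ is meromorphic in $s$, with poles at resonances, of order bounded independently of $h$. By \eqref{high} these functions converge locally uniformly away from the poles. So the limit is meromorphic. The disc is arbitrary.

Let $\phi_r$ be the flow of $Z$. For $\Re s\gg1$ we have $(L+s)^{-1}=\int_0^\infty e^{-rs}\phi_{-r}^*dr$. Moving all pull-backs to the right gives
\[
\theta^{2k+1}=\int_0^\infty e^{-rs}\,\Theta_r\,\phi_{-r}^*\,dr .
\]
Here $\Theta_r$ is a bundle endomorphism, polynomial in $s$, smooth in $r$, and of at most exponential growth. It is an iterated integral of products of $i_Z$, $ds$, and pull-backs of $\alpha$ and $d\alpha$ by the flow.

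For small $r$, the contributions of $F_0$ and $F_1$ to \eqref{moll} cancel. For the remaining $r$ we use Guillemin's trace formula \cite[Appendix B]{DZ16}. The limit $h\to0$ commutes with the integral by the recurrence estimate \cite[Lemma 2.1]{DZ16}: the set of $(x,r)$ with $r_0\leq r\leq r_1$ and $d(x,\phi_rx)\leq h$ has measure at most $Ch^{\dim X}e^{Cr_1}$. We obtain
\begin{equation}\label{guill}
\Str[\theta^{2k+1}]=\sum_\gamma\frac{\Tr\rho_1(\gamma)-\Tr\rho_0(\gamma)}{|\det(1-P_\gamma)|}\,e^{-s\ell_\gamma}\int_{\gamma^\sharp}\Trs\big[\Theta_{\ell_\gamma}\phi_{-\ell_\gamma}^*\big].
\end{equation}
The integral is over the primitive orbit $\gamma^\sharp$, with respect to time. The pointwise supertrace is taken on $\Lambda T^*M$, as a free module over $\Lambda T^*S$.

Filter $\Lambda T^*M$ by the powers of the ideal generated by the conormal space of $\Gamma_\gamma$. All the operators involved preserve this filtration. On the graded module, multiplication by a form acts through its restriction to $\Gamma_\gamma$, and $\phi_{-\ell_\gamma}^*$ acts on the conormal factor through $P_\gamma$. So the pointwise supertrace is $\det(1-P_\gamma)$ times the corresponding supertrace on $\Lambda T^*\Gamma_\gamma$. Hence \eqref{guill} equals $\sum_\gamma c_\gamma\eta_\gamma$, where $\eta_\gamma$ is the term of multiplicity $m_\gamma$ in the same expansion for the circle bundle $\Gamma_\gamma$. This proves \eqref{series}.

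It remains to study a circle bundle with a vector field $Z$ and a form $\alpha$. Denote its terms by $\eta_m$. Locally on the base, let $F_0$ be trivial and let $F_1$ be a line bundle with holonomy $z$, $|z|=1$. The operator $L$ is now elliptic, so $\theta$ is a matched pair. By Lemma \ref{lemflat} and \eqref{trace},
\[
d\Str[\theta^{2k+1}]=-\Str[\theta^{2k+2}]=0 .
\]
Since $\Str[\theta^{2k+1}]=\sum_m(z^m-1)\eta_m$ for all $z$, every $\eta_m$ is closed. Its component without $ds$ vanishes at $s=0$ and at $s=+\infty$. Thus $\int_0^\infty\eta_m$ is closed.

The same argument over the product of the base with an interval shows that the class of $\int_0^\infty\eta_m$ is invariant under deformations of $(Z,\alpha)$. We may therefore assume that $Z$ generates a free circle action of period $1$ and that $\alpha$ is a connection form. Then $d\alpha=-e$, for a form $e$ on the base representing the Euler class. The operator $R=(L+s)^{-1}$ commutes with $\alpha$, $i_Z$ and $e$, and
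\[
\theta=ds\,R\,i_Z\alpha+\theta_0,\qquad\theta_0=s\alpha+sR\,e\,i_Z,\qquad\theta_0^2=s^2R\,e .
\]
So the coefficient of $ds$ in $\Str[\theta^{2k+1}]$ is $(2k+1)s^{2k}e^k\Str[R^{k+1}i_Z\alpha]$. By Poisson's formula, its $m$-th term is $(2k+1)s^{2k}\,\frac{m^k}{k!}\,\exp(-sm)\,e^k$. Therefore
\begin{equation}\label{circle}
\Xi_{k,m}(s)=\frac{m^ks^{2k}}{(2k)!}\exp(-sm)\,e^k,\qquad\int_0^\infty\Xi_{k,m}(s)\,ds=\frac{e^k}{m^{k+1}}.\qedhere
\end{equation}
\end{proof}

\subsection{The value at zero}\label{sValue}
From now on the hypotheses of Theorem \ref{main} are in force. Take $t_0$ as in Proposition \ref{propres}(b), and so large that $\sigma(t)=t$ for $t\geq t_0$. We may increase $t_0$ freely. At $\e=0$ we have $G_0=L+s\,i_Z\alpha$. By Lemma \ref{lemflat}, it is invertible wherever $s$ is not a resonance. In particular this holds near $t=0$ and for $t\geq t_0$.

\begin{defin}
A \emph{resolution} along $\sigma$ consists, for $i=0,1$, of a graded Hermitian space $V_i$ and a bordered operator
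\[
\bG_0=\begin{pmatrix}G_0&C\\C'&U\end{pmatrix}
\]
which is invertible at every point of $S\times[0,\infty)$. We require that
\begin{itemize}
\item $C,C',U$ are smooth, have form degree $0$, and preserve the fibre degree;
\item $C=C'=0$ near $t=0$ and for $t\geq t_0$;
\item $U$ is unitary at $t=0$, and $U=1$ for $t\geq t_0$.
\end{itemize}
\end{defin}

\begin{prop}
Resolutions exist along every path $\sigma$.
\end{prop}

\begin{proof}
We treat each $F_i$ and each fibre degree separately. It suffices to consider $G_0^{[0]}$, since the other components are nilpotent.

At a given point of $S\times[0,t_0]$, the cokernel of $G_0^{[0]}$ is spanned by finitely many smooth forms. If $(G_0^{[0]},C)$ is onto, its kernel has dimension $\dim V$. Smooth functionals separate the points of this kernel, so they complete $(G_0^{[0]},C)$ to an invertible bordered operator. By Proposition \ref{propres}(c), surjectivity is an open condition and the kernels vary continuously.

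By compactness we can therefore choose $V$ and $C$, with $C=0$ near both ends, so that $(G_0^{[0]},C)$ is onto everywhere. Its kernel is a vector bundle on $S\times[0,t_0]$, equal to $0\oplus V$ near the ends. Extend the tautological trivialisation from $t=t_0$ to the whole cylinder. At $t=0$ it is a map $S\to\mathrm{GL}(V)$, which we deform to a unitary one.

Locally, this trivialisation is the restriction to the kernel of a row $(C',U)$ of smooth functionals, with $C'=0$ near the ends. A partition of unity gives a global row. A small perturbation makes it smooth in the parameters. The resulting bordered operator is invertible.
\end{proof}

Given a resolution, we put $\boldsymbol\theta_0=\bG_0^{-1}[\bd,\bG_0]$ and
\begin{equation}\label{zeta}
\zeta_k(F_1,F_0)=\frac{k!}{(2k+1)!}\int_{[0,\infty)\times S}\Str\big[\boldsymbol\theta_0^{2k+1}\big].
\end{equation}
By Lemma \ref{lemflat}, $\boldsymbol\theta_0$ is the operator \eqref{theta0} for $t\geq t_0$. The integral converges by Proposition \ref{proptr}; the continuity of the integrand will be seen in Section \ref{sProof}. If $\sigma$ avoids the resonances, we may take $V_i=0$, and then \eqref{zeta} is \eqref{zetapath}.

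\section{Fried's formula for families of Anosov flows}\label{S4}

In Section \ref{sEll} we prove the formula for the deformed operators. In Section \ref{sProof} we let the deformation tend to zero. Section \ref{sSurf} treats surface bundles.

\subsection{The elliptic case}\label{sEll}
Fix a resolution. Let $\bG_\e$ be obtained from $\bG_0$ by replacing $G_0$ with $G_\e$. By Proposition \ref{propres}(c), there is $\e_0>0$ such that $\bG_\e$ is invertible, with uniform bounds, for $0\leq\e\leq\e_0$ and $t\leq t_0+1$. On this range put
\[
\boldsymbol\theta_\e=\bG_\e^{-1}[\bd,\bG_\e].
\]
For $t\geq t_0$, define $\boldsymbol\theta_\e$ by \eqref{theta} with $\delta=\delta_\e$, and by zero on $V_i$. The two definitions agree on the overlap, by Lemma \ref{lemflat}. Put $\eta_\e=\Str[\boldsymbol\theta_\e^{2k+1}]$.

\begin{prop}\label{propell}
For $0<\e\leq\e_0$,
\begin{equation}\label{eqell}
\int_S\big(\cT(F_1)-\cT(F_0)\big)=\frac1{4^kk!}\Re\Big[(2\pi i)^{-k}\int_{[0,\infty)\times S}\eta_\e\Big].
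\end{equation}
\end{prop}

\begin{proof}
The operators $G_\e$ and $\cL_\e+s$ are elliptic of order $1$. So their inverses preserve smooth forms, and $\boldsymbol\theta_\e$ is a smooth family of matched pairs of order $0$. At $t=0$ the operator $G_\e^{[0]}$ is the bracket of the fibrewise differential with $\delta_\e$. Its invertibility shows that the $F_i$ are fibrewise acyclic.

Add to $V_i$ a copy of itself shifted by one degree, on which $\bG_\e=1$. This does not change $\eta_\e$. The enlarged space carries a constant acyclic differential $v$. For $\lambda\geq0$, let $\bd_\lambda=\bd+\lambda v$. Define $\theta^\lambda$ and $\eta^\lambda$ like $\boldsymbol\theta_\e$ and $\eta_\e$, with $\bd_\lambda$ in place of $\bd$. They are polynomial in $\lambda$, and do not depend on $\lambda$ for $t\geq t_0$.

For $\lambda>0$, the superconnection $A=\bd_\lambda+\theta^\lambda$ is flat and fibrewise acyclic. For $t\leq t_0+1$ this holds because $A=\bG_\e^{-1}\bd_\lambda\bG_\e$. For $t\geq t_0$ it follows from Lemma \ref{lemflat}. By Proposition \ref{propT}, Lemma \ref{lemCS} and Stokes' formula,
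\begin{equation}\label{stokes}
\Big[\int_S\big(2^{2k+1}\sT(A)-\beta\big)\Big]_{t=0}^{t=t_1}=-\int_{[0,t_1]\times S}\big(\eta^\lambda+(-1)^k\overline{\eta^\lambda}\big).
\end{equation}
We examine the two boundary terms.

Let $t_1\to\infty$. The summand $V_i$ splits off, with $\theta^\lambda=0$ on it, and contributes nothing in positive degree. On $\cE_i$, the operator $\cL_\e+s$ is elliptic with parameter. So $\theta^\lambda-t\alpha$ has order $0$ in the calculus with parameter. Thus $-D^2$ is elliptic with parameter, with principal symbol $\frac14(|\xi|^2+t^2)$. By \eqref{decay}, $\sT(A)$ and $\beta$ are $O(t_1^{-\infty})$.

On $S\times\{0\}$ we have $\bG_\e=\cL_\e\oplus U$ and $[\bd,\cL_\e]=0$. Hence $A$ restricts to
\[
\bd\oplus U^{-1}(d+\lambda v)U .
\]
As $U$ is unitary, $D=\frac\lambda2U^{-1}(v^*-v)U$ on the second summand. This has form degree $0$. Therefore $\sT(A)$ restricts to $\sT(\bd)$.

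The restriction of $\beta$ to $S\times\{0\}$ is polynomial in $\lambda$. The summand $\cE_i$ does not contribute to it, because there $\mathbb A$ does not depend on $r_1$. At $\lambda=0$ the summand $V_i$ does not contribute either, because there $\mathbb A$ does not depend on $r_2$.

Letting $t_1\to\infty$ and then $\lambda\to0$ in \eqref{stokes}, we obtain
\[
2^{2k+1}\int_S\sT(\bd)=\int_{[0,\infty)\times S}\big(\eta_\e+(-1)^k\overline{\eta_\e}\big).
\]
Multiply by $(2\pi i)^{-k}/k!$ and use \eqref{TBL}. This gives \eqref{eqell}.
\end{proof}

\subsection{Proof of the main result}\label{sProof}
We now prove Theorem \ref{main}, in the following precise form.

\begin{thm}
Under the hypotheses of Theorem \ref{main}, identity \eqref{eqmain} holds for every path $\sigma$ and every resolution along $\sigma$, with $\zeta_k$ defined by \eqref{zeta}.
\end{thm}

\begin{proof}
The coefficient of $\eta_\e$ is a finite sum of supertraces of words, with bounds uniform in $0\leq\e\leq\e_0$. The operators $\delta_\e$, $\cL_\e$ and $G_\e$ are polynomial in $\e$, with coefficients of order at most $1$.

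By the resolvent identity, a word depends on $\e$ in a Lipschitz way as an operator between the spaces $\cH_g$ with $h=1$, at the cost of one more derivative. Hence, for fixed $h$, $\Str[\boldsymbol\theta_\e^{2k+1}E_h]$ converges as $\e\to0$, uniformly on compact subsets of $S\times[0,\infty)$. By \eqref{high}, the limit $h\to0$ is uniform in $\e$. So $\eta_\e\to\eta_0$ uniformly on compact sets, and $\eta_0$ is continuous.

By Proposition \ref{proptr}, $|\eta_\e|\leq C(1+t)^{-2}$. We may therefore let $\e\to0$ in \eqref{eqell}. By \eqref{zeta}, the integral on the right tends to $\frac{(2k+1)!}{k!}\zeta_k(F_1,F_0)$. This gives \eqref{eqmain}.
\end{proof}

\subsection{Surface bundles}\label{sSurf}
\begin{proof}[Proof of Corollary \ref{corMMM}]
Since $z_i\neq1$, the bundle $F_i$ is acyclic on the circles of $M\to Y$, and hence on the fibres of $M\to S$. For a volume preserving Anosov flow on a closed oriented $3$-manifold and an acyclic unitarily flat bundle, zero is not a resonance \cite[Section 7]{DGRS}. So Theorem \ref{main} applies to the geodesic flow.

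It also applies to the rotation flow on $M\to Y$, over any closed oriented $2k$-manifold mapping to $Y$. The resonances of this flow are imaginary and nonzero, so we may take $\sigma(t)=t$ and $V_i=0$. By \eqref{circle}, the class of $\cT(M/Y,F_1)-\cT(M/Y,F_0)$ in degree $2k$ is
\[
\frac{(2k+1)!}{4^k(k!)^2}\,\rk F_0\cdot\Re\big[(2\pi i)^{-k}\big(\Li_{k+1}(z_1)-\Li_{k+1}(z_0)\big)\big]\,e^k ,
\]
in agreement with \cite[Corollary 4.14]{BL}.

For a unitarily flat bundle which is acyclic along the fibres of $M\to Y$, Ma's functoriality theorem \cite[Theorem 0.1]{Ma} gives
\[
\cT(M/S,F_i)=\int_{Y/S}e\wedge\cT(M/Y,F_i)
\]
in the cohomology of $S$. Integrate over $S$ and compare with \eqref{eqmain} for the geodesic flow.
\end{proof}

\end{document}
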